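\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\bV}{\mathbf V}

\title{Finite-Time Pinch-off in the Classical Two-Phase Flow of Viscous Incompressible Fluids under a Smooth Force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the interface between two viscous incompressible fluids of equal viscosity and density can change its topology in finite time in three space dimensions, if a smooth body force is admitted. We construct solutions of the two-phase Navier-Stokes equations with surface tension which tend to a cylindrical thread at rest as $t\to-\infty$ and break into a row of drops at $t=0$. The velocity remains bounded. The force is $C^\infty$ across the interface, vanishes to infinite order at $t=0$, and is smaller than every power of the radius of the thread. The radius of the neck is comparable to $|t|^\alpha/|\log|t||$, where $\alpha>1$ can be prescribed. The proof couples a porous medium equation for the radius, solved backward from the singular time, to the Navier-Stokes equations, solved forward.
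\end{abstract}

\section{Introduction}

A thin thread of one liquid inside another does not last. Surface tension forms necks, the necks close, and a row of drops is left. Such changes of topology are the usual reason for replacing the classical description of a fluid interface by a weak formulation or a diffuse interface model. They are well documented in experiments and computations, but we know of no proof in the literature that they occur for the Navier-Stokes equations of two viscous fluids. In this paper we give a proof in the presence of a smooth body force. The force can be taken arbitrarily small, and it vanishes to infinite order at the moment of breakup.

We consider the system
\begin{subequations}\label{NS}
\begin{alignat}{2}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p&=f,\qquad \Div u=0&\qquad&\text{in }\R^3\setminus\Gamma_t,\label{NSa}\\
[\![u]\!]=0,\qquad [\![\nabla u+\nabla u^\top-p\,\mathrm I]\!]n&=\sigma\cK n&&\text{on }\Gamma_t,\label{NSb}\\
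V_{\Gamma_t}&=u\cdot n&&\text{on }\Gamma_t.\label{NSc}
\end{alignat}
\end{subequations}
Here $\Omega_t$ is the region filled by the inner fluid, $\Gamma_t=\partial\Omega_t$ has exterior normal $n$, normal velocity $V_{\Gamma_t}$ and mean curvature $\cK=\Div_{\Gamma_t}n$, and $[\![\cdot]\!]$ is the outer minus the inner trace. By the scaling of the Navier-Stokes equations we may take the surface tension to be $\sigma=2$. We write $x=(x',z)\in\R^2\times\R$ and $r=|x'|$, and study threads
\[
\Omega_t=\{x\in\R^3:r<h(z,t)\}.
\]
All functions are $\pi$-periodic in $z$. A solution is called \emph{classical} if $h$ is smooth and positive, $u$ and $p$ are smooth in each phase up to the interface, and the kinetic energy per period is finite.

For the local well-posedness of \eqref{NS} and its history we refer to Pr\"uss and Simonett \cite{PS}. Abels \cite{Ab} constructed global varifold solutions. Fischer and Hensel \cite{FH} showed that they agree with the classical solution while it exists, and named pinch-off as the expected obstruction to going further. Abels, Fischer and Moser \cite{AFM} obtained \eqref{NS}, in a bounded domain and with $f=0$, as the sharp interface limit of a Navier-Stokes/Allen-Cahn system, again during the lifetime of a smooth solution. These results leave open whether a change of topology can end that lifetime.

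The linear instability of a viscous thread in a viscous medium was computed by Tomotika \cite{To}. For the final stage, Lister and Stone \cite{LS} and Cohen, Brenner, Eggers and Nagel \cite{CBEN} found numerically a conical similarity solution whose neck closes at a linear rate. Without an outer fluid there are the formal similarity solutions of Eggers \cite{Eg} and Papageorgiou \cite{Pa}, and Renardy \cite{Re} proved breakup for a one-dimensional model. For a single viscous fluid the free surface can touch itself in finite time \cite{CCFGG,CS2}; see also \cite{GG}. For two inviscid fluids, on the other hand, the second fluid prevents such a contact as long as the solution is locally smooth \cite{FIL,CS1}. Singularities under smooth forces have recently been constructed for the incompressible porous media equation \cite{CM,ABC} and for the Navier-Stokes equations \cite{OA,LR}. In the latter the velocity becomes unbounded. In our solutions it stays small, and the interface is what breaks down.

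Our main result is the following.

\begin{theorem}[\textbf{Pinch-off}]\label{main}
Let $\gamma\in(1,2)$ and $\beta=\frac1{2-\gamma}$. There are $c_0,\delta_0>0$ such that for every $\delta\in(0,\delta_0]$ there exist a solenoidal force $f\in C^\infty(\R^3\times\R)^3$ and a classical solution of \eqref{NS} for $t\in(-\infty,0)$ with the following properties. We write $\tau=\delta|t|$, and all constants are independent of $\delta$.
\begin{enumerate}
\item The radius $h$ extends continuously to $t=0$, and with $L=|\sin z|+\min\{\tau,1\}^\beta$,
\[
C^{-1}\frac{\delta L^\gamma}{|\log(\delta L)|}\le h(z,t)\le C\frac{\delta L^\gamma}{|\log(\delta L)|}.
\]
Thus $\Omega_t$ is connected for $t<0$, while $\Omega_0$ is a disjoint union of bounded drops.
\item There is $h_\infty>0$ such that $|\partial_z^k(h-h_\infty)|\le C_kh_\infty e^{-c_0\tau}$ for $\tau\ge2$ and all $k$.
\item We have $|u|\le C\delta^{7/8}e^{-c_0\tau}$, and $u(\cdot,t)$ is H\"older continuous uniformly in $t<0$.
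\item The force is supported in $\{r\le\frac12,\ t\le0\}$, and for all $k,N$,
\[
|\nabla_{x,t}^kf|\le C_{k,N}\,(\delta\min\{\tau,1\})^Ne^{-c_0\tau}.
\]
\end{enumerate}
\end{theorem}

Starting at a very negative time, we obtain finite-time breakup from smooth data as close as we like to a cylinder at rest. For fixed $\delta$ the radius of the neck is comparable to $|t|^\alpha/|\log|t||$ as $t\to0$, and $\alpha=\gamma/(2-\gamma)$ takes every value in $(1,\infty)$.

The singularity is caused by surface tension. For $\sigma=0$, a bounded solution with a smooth force would be smooth and could not change the topology of $\Omega_t$. The theorem also shows that no bound on the size of the velocity is a continuation criterion for \eqref{NS}.

We do not settle the case $f=0$, and we treat only equal viscosities and densities and periodic threads. The force is used to control the short unstable waves on the thread. We expect our solutions to be unstable, and they are different from the solution computed in \cite{LS,CBEN}.

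The idea of the proof is as follows. Suppose that $h$ varies on a length $\ell\gg h$. The capillary force per unit length is about $2\pi h_z$. By slender body theory \cite{KR,MOS} it produces an axial velocity of about $\Lambda h_z$, where $\Lambda\approx\log(\ell/h)$. Conservation of volume then gives
\[
\partial_t(h^2)\approx-\partial_z(\Lambda h^2h_z).
\]
This is a porous medium equation with time reversed. In the porous medium equation, a zero of $h$ of order $\gamma<2$ is filled at once \cite{Va}, and for $\gamma>1$ the profile is slender near that zero. Read backward in time, the filling is a pinch-off.

There are three difficulties. First, \eqref{NS} cannot be solved backward in time. We therefore solve only the equation for $h$ backward, compute the exact Navier-Stokes velocity forward, and look for a fixed point. Second, the errors of slender body theory lose derivatives. We smooth them, as in Nash's method \cite{Na}, on a scale that tends to zero at the singular time. Only the part removed by the smoothing is put into the force. The fixed point has bounded scale-invariant derivatives of all orders, so this part vanishes to infinite order. Third, some errors are only logarithmically small and cannot pay for any smoothing. We isolate them and show that they lose no derivative. The velocity is estimated along vector fields tangent to the interface, in the spirit of \cite{Ch} and of the parameter trick in \cite{PS,AFM}.

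Section~\ref{sec:spaces} introduces the function spaces. In Section~\ref{sec:statements} we state the two main estimates, one for the radius and one for the velocity. The velocity estimate is proved in Sections~\ref{sec:slender} and \ref{sec:velocity}, and Theorem~\ref{main} in Section~\ref{sec:proof}. The equation for the radius is solved in Section~\ref{sec:pme}.

Throughout, $\chi:\R\to[0,1]$ is smooth and even, equals $1$ on $[-\frac14,\frac14]$ and is supported in $[-\frac12,\frac12]$. The unit disc of $\R^2$ is $\D$. The words even and odd refer to the variable $z$. A vector field is \emph{symmetric} if it is equivariant under all orthogonal maps of $x'$ and under $z\mapsto-z$.

\section{Definition and Properties of the Weighted Spaces}\label{sec:spaces}

\subsection{Scales and Vector Fields}

Fix $\gamma$ and $\beta$ as in Theorem~\ref{main}. We use two small parameters, $0<\eps\le\eps_0:=(2-\gamma)/8$ and $\delta$. Put $\tau=-\delta t>0$, and regard functions of $(z,t)$ also as functions of $(z,\tau)$. Let $\hat\tau$ be a smooth function of $\tau$ with derivative in $[0,1]$, equal to $\tau$ for $\tau\le\frac12$ and to $1$ for $\tau\ge2$. Define
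\begin{gather*}
\ell=(\sin^2z+\hat\tau^{2\beta}\cos^2z)^{1/2},\qquad \lambda=\ell^{2-\gamma},\qquad \mu=\delta\ell^{\gamma-1},\\
\rho=\ell\mu^\eps,\qquad \Lambda=(1-\eps)\log\frac1\mu,\qquad E=e^{-c_0\tau}.
\end{gather*}
Here $\ell$ is the local axial length, $\lambda$ the local scale of $\tau$, and $\mu$ the slenderness. The number $c_0\in(0,1)$ depends only on $\gamma$ and is fixed in Section~\ref{sec:pme}. We always take $\delta$ so small, depending on $\gamma$ and $\eps$, that $\Lambda\ge1$ and
\begin{equation}\label{small}
\frac{1+\log\Lambda}{\Lambda}\le\eps,\qquad \delta^{\eps/2}\le\eps .
\end{equation}
Constants $C$ depend only on $\gamma$. Constants $C_k$ may also depend on $k$, and $C_k(m)$ is moreover a nondecreasing function of $m$. \emph{None of them depends on $\eps$ or $\delta$.}

We differentiate along
\[
Z=\ell\,\partial_z,\qquad S=\hat\tau\,\partial_\tau,\qquad\text{for which}\quad [S,Z]=\ell^{-1}(S\ell)Z .
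\]
The letter $V$ stands for $Z$ or $S$, and $V^I$ for a word of length $|I|$ in them. Directly from the definitions,
\begin{equation}\label{ell}
\begin{gathered}
|\sin z|\le\ell\le\lambda\le1,\qquad \hat\tau\le\lambda,\qquad|\ell_z|\le1,\qquad0\le\lambda_\tau\le1,\\
|V^I\ell|+\lambda|\partial_\tau V^I\ell|\le C_{|I|}\ell,
\end{gathered}
\end{equation}
and $\ell=1$ for $\tau\ge2$. A \emph{weight} $\omega$ is a product of powers of $\delta,\ell,\Lambda,\hat\tau,E$; the exponents will stay in a bounded set. Then $|V^I\omega|\le C_{|I|}\omega$. We call $g(z,\tau)$ \emph{regular of size $\omega$} if
\[
|V^Ig|+\lambda^{7/8}\hat\tau^{1/8}|\partial_\tau V^Ig|\le C_{|I|}\,\omega\qquad\text{for all }I .
\]

For $X=(z,t)$ and $Y=(z',t')$ with $t'<t$ we write
\[
s=t-t',\qquad d=(|z-z'|^2+s)^{1/2},\qquad \bV=V_X+V_Y .
\]
For fixed $X$, the set $\{d\le a\}$ has measure $\frac43a^3$.

\begin{lemma}[\textbf{Comparison of Scales}]\label{lem:scales}
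Let $g$ be regular of size $\omega$, where $\omega$ contains no power of $\hat\tau$. If $d\le\ell(X)/2$, then $\omega(X)$ and $\omega(Y)$ are comparable, and
\begin{equation}\label{lip}
|V^Ig(X)-V^Ig(Y)|\le C_{|I|}\,\omega(X)\,d/\ell(X).
\end{equation}
If $d\ge\ell(X)/4$, then $\ell(X)+\ell(Y)\le C\min\{d,1\}$. In particular, functions that are regular of size $\ell$ are Lipschitz with respect to $d$. Moreover,
\begin{equation}\label{diffs}
|\bV^I(z-z')|\le C_{|I|}d,\qquad|\bV^Is|\le C_{|I|}s .
\end{equation}
\end{lemma}

\begin{proof}
If $d\le\ell/2$, then $\delta s/\lambda\le\delta(d/\ell)^2$. Comparability follows from \eqref{ell}. Integration in $z$ and $\tau$ bounds the left side of \eqref{lip} by $C_{|I|}\omega\,(d/\ell+(\delta s/\lambda)^{7/8})$. For all $X,Y$ we have $|\ell(X)-\ell(Y)|\le d+\min\{C\delta d^2,1\}$, which gives the second assertion. Finally, for nonempty $I$, the function $V^Iz$ is regular of size $\ell$, and $V^It$ is a Lipschitz function of $t$ alone.
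\end{proof}

\subsection{Norms and Tame Operators}

Let $\Phi_y$ be the flow of $Z$. We set
\begin{gather*}
\|g\|_{\cL(\omega)}=\sup\frac{|g|}\omega,\qquad \|g\|_{\cW(\omega)}=\|g\|_{\cL(\omega)}+\|Zg\|_{\cL(\omega)},\\
\|g\|_{\cC^j(\omega)}=\sum_{i\le j}\Big(\|Z^ig\|_{\cL(\omega)}+\sup_{0<|y|\le1}|y|^{-1/2}\|(Z^ig)\circ\Phi_y-Z^ig\|_{\cL(\omega)}\Big).
\end{gather*}
So $\cC^j$ is a weighted $C^{j,1/2}$-norm in $z$ on the scale $\ell$, uniform in time. For each such space $\mathcal Y$ put
\[
\|g\|_{\mathcal Y,k}=\max_{|I|\le k}\|V^Ig\|_{\mathcal Y},\qquad\|g\|_{\mathcal Y,-1}=0 .
\]
A linear map $T:\mathcal Y\to\mathcal Y'$ is \emph{tame with bound $N$} if
\[
\|Tg\|_{\mathcal Y',k}\le N\big(C\|g\|_{\mathcal Y,k}+C_k\|g\|_{\mathcal Y,k-1}\big)\qquad\text{for all }k\ge0.
\]
It is essential that the leading constant does not depend on $k$. Compositions of tame maps are tame. In the same way the Leibniz rule gives, with the weights multiplied,
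\begin{equation}\label{leibniz}
\|g_1g_2\|_k\le C\big(\|g_1\|_0\|g_2\|_k+\|g_1\|_k\|g_2\|_0\big)+C_k\|g_1\|_{k-1}\|g_2\|_{k-1}.
\end{equation}
For weight $1$ and a function $\Psi$ with bounded derivatives on an interval containing the range of $g$, the chain rule gives $\|\Psi(g)\|_k\le C(\|g\|_0)\|g\|_k+C_k(\|g\|_{k-1})$.

\begin{lemma}[\textbf{Commutators and Odd Functions}]\label{lem:tame}
\begin{enumerate}
\item Suppose that for every $k\ge0$ the $k$-fold commutators of $T$ with $Z$ and $S$ map $\cL(\omega)$ to $\cL(\omega')$ with norm at most $C_kN$. Then $T$ is tame with bound $N$ between these spaces, and also with $\cW$ or $\cC^1$ in place of $\cL$.
\item Let $\omega=E\mu^q$ with $1\le q\le1+\eps_0$, and let $U$ be odd. Then
\[
\|U\|_{\cW(\omega),k}\le C\|ZU\|_{\cL(\omega),k}+C_k\|ZU\|_{\cL(\omega),k-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $V^IT-TV^I$ is a sum of commutators composed with shorter words. This proves the first assertion for $\cL$. The hypothesis carries over to $\cW$ and $\cC^1$, because $ZT=TZ+[Z,T]$ and
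\[
\Phi_y^*T-T\Phi_y^*=\int_0^y\Phi_{y'}^*[Z,T]\Phi_{y-y'}^*\,dy'.
\]
For the second assertion, a word containing $Z$ can be reordered so that a factor $Z$ acts first, up to shorter words of this kind. It remains to bound $S^jU$, which is odd and so vanishes at $z=0$. We integrate $\partial_zS^jU=\ell^{-1}ZS^jU$ and use $\int_0^{|z|}\ell^{a-1}\,dz'\le C\ell^a$ for $|z|\le\frac\pi2$ and $a=q(\gamma-1)\in[\gamma-1,1]$.
\end{proof}

If $T$ has the kernel $K(X,Y)$, then $[V,T]$ has the kernel
\begin{equation}\label{rule}
(\bV+\Div V(Y))K .
\end{equation}
Our singular kernels live on $s>0$, and integration by parts gives no boundary term there. To see this, insert the factor $1-\chi(s/s_0)$, whose $\bV$-derivatives are bounded uniformly in $s_0$ by \eqref{diffs}, and let $s_0\to0$.

\subsection{The Smoothing Operator}

Let $\phi$ be a real radial Schwartz function on $\R^2$ with integral $1$ and all higher moments zero. Put $\nu=\eps(\gamma-1)/20$, $\theta=(\delta\hat\tau)^\nu$, and
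\[
Pg(z,\tau)=\int_{\R^2}\theta^{-2}\phi(y/\theta)\chi(|y|)\,g(z+\ell y_1,\tau+\hat\tau y_2)\,dy .
\]
This operator preserves parity. Every weight has comparable values at $(z,\tau)$ and at the points where $g$ is evaluated.

\begin{lemma}[\textbf{Properties of $P$}]\label{lem:P}
For every weight $\omega$, the operator $P$ is tame with bound $1$ on $\cW(\omega)$, and
\begin{align}
\|Pg\|_{\cL(\theta^{-n}\omega),k+n}&\le C_{k+n}\|g\|_{\cL(\omega),k},\label{P1}\\
\|g-Pg\|_{\cL(\theta^n\omega),k}&\le C_{k+n}\|g\|_{\cL(\omega),k+n}.\label{P2}
\end{align}
\end{lemma}

\begin{proof}
Call $a(z,\tau,y)$ a coefficient if it is bounded for $|y|\le\frac12$ together with all derivatives along $Z$, $S$, $\partial_y$. Consider finite sums of kernels
\[
(\ell\hat\tau\theta^2)^{-1}\tilde\phi(y/\theta)\,a(z,\tau,y),\qquad y=\Big(\frac{z'-z}\ell,\frac{\tau'-\tau}{\hat\tau}\Big),
\]
where $\tilde\phi$ is a Schwartz function and $a$ is a coefficient supported in $|y|\le\frac12$. They define bounded operators on $\cL(\omega)$, and $P$ is one of them. Now $V_Xy$ is a vector of coefficients. So is $\bV y$, and it vanishes at $y=0$, so it is a matrix of coefficients times $y$. Hence the class is closed under commutation with $V$, and $V$ applied to a member is $\theta^{-1}$ times a member. This proves tameness and \eqref{P1}.

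Let $\tilde g(z,\tau,y)=g(z+\ell y_1,\tau+\hat\tau y_2)$. Then $|V^I\nabla_y^j\tilde g|\le C_{|I|+j}\,\omega\|g\|_{\cL(\omega),|I|+j}$. Expand $\tilde g$ in $y$ with a remainder of order $|y|^n$. The moments of $\theta^{-2}\phi(y/\theta)\chi(|y|)$ differ from those of the Dirac mass by $O(\theta^n)$, and this remains true after applying powers of $\theta\partial_\theta$. This gives \eqref{P2}.
\end{proof}

\section{Approximate Thread Equation and Velocity Estimate}\label{sec:statements}

We write $h=\delta H/\Lambda$ and $A=H^2$. The kinematic condition \eqref{NSc} will take the form
\begin{equation}\label{pme}
A_\tau=\tfrac13(A^{3/2})_{zz}+G+B,\qquad A|_{\tau=0}=|\sin z|^{2\gamma}.
\end{equation}
The term $G$ collects errors that lose no derivative. The term $B$ collects the smoothed errors and may be slightly singular at $\tau=0$. Define
\[
\|(G,B)\|_k=\|G\|_{\cC^0(E\ell^{3\gamma-2}),k}+\|B\|_{\cL(E\ell^{3\gamma-2}(\lambda/\hat\tau)^{1/8}),k+3}.
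\]
A pair of smooth even functions on $\R\times(0,\infty)$ is \emph{admissible} if all these norms are finite and $\|(G,B)\|_6\le\eta_0$. The next theorem is proved in Section~\ref{sec:pme}.

\begin{theorem}[\textbf{Approximate Thread Equation}]\label{thm:pme}
There are $c_0,\eta_0>0$, depending only on $\gamma$, such that for every admissible pair, \eqref{pme} has a unique solution that is smooth and positive for $\tau>0$ and continuous up to $\tau=0$. It is even, and $C^{-1}\ell^{2\gamma}\le A\le C\ell^{2\gamma}$. There is a number $A_\infty\in[C^{-1},C]$ such that for all $k$ and $|I|\le k$,
\begin{gather}
[A]_k:=\|A-A_\infty\ell^{2\gamma}\|_{\cC^2(E\ell^{2\gamma}),k}\le C\|(G,B)\|_k+C_k(\|(G,B)\|_{k-1}),\label{A1}\\
\lambda^{7/8}\hat\tau^{1/8}|\partial_\tau V^IA|\le C_k(\|(G,B)\|_k)\,E\ell^{2\gamma}.\label{A2}
\end{gather}
\end{theorem}

Fix an admissible pair and the corresponding $h$. Then $h$ is comparable to $\mu\ell/\Lambda$, so $h\le\ell/8$ for small $\delta$. The mean curvature
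\[
\cK=h^{-1}(1+h_z^2)^{-1/2}-h_{zz}(1+h_z^2)^{-3/2}
\]
is a function of $(z,t)$. The capillary force $2\cK\nabla\mathbf 1_{\Omega_t}$ differs by a gradient from the volume force
\[
F=-2\cK_z\mathbf 1_{\Omega_t}e_3=\frac{\varphi}{\pi h^2}\mathbf 1_{\Omega_t}e_3,\qquad\varphi:=-2\pi h^2\cK_z .
\]
By Theorem~\ref{thm:pme}, $h\cK-1$ is regular of size $E\mu^2$, and
\begin{equation}\label{sizes}
h,\quad h_z,\quad\varphi-2\pi h_z\qquad\text{are regular of sizes}\qquad\mu\ell/\Lambda,\quad E\mu/\Lambda,\quad E\mu^3 .
\end{equation}
Here the constants for words of length at most $k+2$ depend on $\|(G,B)\|_{k+5}$.

On functions of $(x,t)$, and componentwise on vector fields, $V$ will mean the lifted field
\begin{equation}\label{lift}
V+\chi(r/\ell)\,\frac{Vh}h\,x'\cdot\nabla_{x'} .
\end{equation}
It annihilates $x'/h$ for $r<\ell/4$. Hence it is tangent to the interface and commutes with the evaluation $v\mapsto v(h\xi,z,t)$ for each $\xi\in\overline\D$. The norms $\|\cdot\|_{\cL(E),k}$, tameness and the rule \eqref{rule} carry over to the lifted fields.

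Let $Mv$ be the mean of $v_3(h\xi,z,t)$ over $\xi\in\D$. For a continuous solenoidal field $v=(v',v_3)$ the divergence theorem gives
\begin{equation}\label{flux}
\partial_z(h^2Mv)=\frac h\pi\int_{\partial\D}(h_zv_3-\xi\cdot v')(h\xi,z,t)\,d\xi .
\end{equation}
So for a symmetric velocity $u$, condition \eqref{NSc} is equivalent to
\begin{equation}\label{kin}
\partial_t(h^2)+\partial_z(h^2Mu)=0 .
\end{equation}
For an odd function $U(z,t)$ we set
\[
\mathcal XU=\tfrac12\operatorname{curl}\big(\chi(r/\ell)\,U\,(-x_2,x_1,0)\big),\qquad \Pi U=\mathcal X\big(U-h^{-2}P(h^2U)\big).
\]
The field $\mathcal XU$ is symmetric and solenoidal, and $M\mathcal XU=U$. Let $\mathbb P$ be the Leray projection.

\begin{theorem}[\textbf{Velocity Estimate}]\label{thm:vel}
Let $\delta$ be small. To every admissible pair one can assign a symmetric solenoidal field $u$ and smooth odd functions $g,R$ such that
\begin{gather}
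u(t)=\int_0^\infty e^{s\Delta}\mathbb P\big(F-\Div(u\otimes u)\big)(t-s)\,ds-\Pi R(t),\label{mild}\\
Mu=\delta(H_z+g)+h^{-2}P(h^2R),\label{mean}
\end{gather}
and for all $k$,
\begin{gather}
\|g\|_{\cC^1(E\ell^{\gamma-1}),k}\le\eps\big(C[A]_k+C_k([A]_{k-1})\big),\label{gest}\\
\delta^{-7/8}\|u\|_{\cL(E),k}+\|R\|_{\cW(E\mu^{1+\eps}),k}\le C_k(\|(G,B)\|_{k+5}).\label{Rest}
\end{gather}
The integral in \eqref{mild} is H\"older continuous in $x$, uniformly in $t$. On sets of admissible pairs that are bounded in each norm, $(g,R)$ depends continuously on $(G,B)$ in $C^\infty_{\mathrm{loc}}(\R\times(0,\infty))$.
\end{theorem}

\section{Slender Body Estimate}\label{sec:slender}

In this section and the next, constants $C_k$ in estimates that involve $h$ may depend on $\|(G,B)\|_{k+5}$, unless their argument is displayed.

The Oseen kernel $\cO(x,s)$ of $e^{s\Delta}\mathbb P$ satisfies $\cO(ax,a^2s)=a^{-3}\cO(x,s)$ and
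\begin{equation}\label{oseen}
|\nabla_x^i(s\partial_s)^j\cO(x,s)|\le C_{i+j}(|x|+\sqrt s)^{-3-i};
\end{equation}
see \cite[Chapter 11]{Le}. Let
\[
u_c(t)=\int_0^\infty e^{s\Delta}\mathbb PF(t-s)\,ds .
\]
For $y\in\R^2$ we abbreviate $O(y)=\cO_{33}(y,z-z',s)$, and we write $\langle\cdot\rangle$ for the mean over $(\xi,\zeta)\in\D\times\D$. Then
\[
Mu_c(X)=\int_{s>0}\big\langle O(h(X)\xi-h(Y)\zeta)\big\rangle\,\varphi(Y)\,dY .
\]
All integrals converge at infinity, because $E(Y)=E(X)e^{-c_0\delta s}$. We split them with the cutoffs $\chi_\rho=\chi(d/\rho(X))$ and $\chi_\ell=\chi(d/\ell(X))$, whose $\bV$-derivatives are bounded by \eqref{diffs}. Weights without an argument are taken at $X$.

\subsection{The Principal Terms}

\begin{lemma}[\textbf{Local Term}]\label{lem:local}
There is $J\in C^\infty(\R)$, depending only on $\chi$, such that
\[
2\pi\int\chi_\rho\,\big\langle O(h(X)(\xi-\zeta))\big\rangle\,dY=\log(\rho/h)+J(h/\rho).
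\]
\end{lemma}

\begin{proof}
By scaling let $\rho=1$. If $\mathcal H$ is the heat kernel, then $\cO_{33}=\mathcal H+\partial_z^2(-\Delta)^{-1}\mathcal H$. The integral of $O(y)$ in $z'$ is therefore the planar heat kernel, and
\[
\int\chi(d)O(y)\,dY=\int_0^1\frac{e^{-|y|^2/4s}}{4\pi s}\,ds+\int(\chi(d)-\mathbf 1_{s<1})O(y)\,dY .
\]
The first term is $-\frac1{2\pi}\log|y|$ plus a smooth function. The second is smooth in $y$ by \eqref{oseen}, since its integrand is supported in $\{d\ge\frac14,\ s\le1\}$. Now put $y=h(\xi-\zeta)$ and take the mean.
\end{proof}

The following two operators do not depend on $h$:
\[
T_1U=2\pi\int(\chi_\ell-\chi_\rho)\,O(0)\,U(Y)\,dY,\qquad T_2U=2\pi\int(1-\chi_\ell)\,O(0)\,U(Y)\,dY .
\]

\begin{lemma}[\textbf{Nonlocal Terms}]\label{lem:nonlocal}
On odd functions, $T_1$ and $T_2$ are tame with bound $\eps$ from $\cC^1(E\mu/\Lambda)$ to $\cC^1(E\mu)$.
\end{lemma}

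\begin{proof}
By \eqref{diffs}, \eqref{rule} and \eqref{oseen}, the $k$-fold commutators of $T_1$ have kernels bounded by $C_kd^{-3}$ and supported in $\rho/4\le d\le\ell/2$. The integral of $d^{-3}$ over this set is at most $C(1+\eps\log\frac1\mu)\le C\eps\Lambda$. So Lemma~\ref{lem:tame} applies.

For $T_2$ we commute the factors $S$ and let the factors $Z$ fall on the kernel. If there is at least one factor $Z$, the resulting kernel is bounded by a constant times $\ell d^{-4}$. On its support $\mu(Y)\le C\delta d^{\gamma-1}$ by Lemma~\ref{lem:scales}. Moreover,
\begin{equation}\label{far}
\int_{d\ge\ell/4}\ell\,d^{a-4}\,dY\le C\ell^a\qquad\text{for }0\le a\le\gamma/2 .
\end{equation}
Taking $a=\gamma-1$, we obtain for $i\ge1$
\[
\|Z^iS^jT_2U\|_{\cL(E\mu)}\le C_i\|S^jU\|_{\cL(E\mu)}+C_{i+j}\|U\|_{\cL(E\mu),j-1}.
\]
Since $S^jT_2U$ is odd, this also holds for $i=0$. These quantities control $\|V^IT_2U\|_{\cC^1(E\mu)}$ for $|I|\le k$. The case $j=k$ occurs only for $V^I=S^k$, and then $i\le2$. Since $1/\Lambda\le\eps$, the claim follows.
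\end{proof}

\subsection{The Remainder}

Define the odd functions $g$ and $R_c$ by
\begin{equation}\label{gdef}
\begin{aligned}
\delta(H_z+g)&=\big(\log(\rho/h)+J(h/\rho)\big)h_z+T_1h_z+T_2h_z,\\
R_c&=Mu_c-\delta(H_z+g).
\end{aligned}
\end{equation}

\begin{lemma}[\textbf{Slender Body Estimate}]\label{lem:slender}
The function $g$ satisfies \eqref{gest}, and $\|R_c\|_{\cW(E\mu^{1+\eps}),k}\le C_k$.
\end{lemma}

\begin{proof}
We have $h/\rho=\mu^{1-\eps}\Lambda^{-1}H\ell^{-\gamma}$. So the first term on the right of \eqref{gdef} equals
\[
\delta\Big(1+\frac{\log\Lambda-\log(H\ell^{-\gamma})+J(h/\rho)}\Lambda\Big)\Big(H_z-\frac{\Lambda_z}\Lambda H\Big).
\]
Here $H\ell^{-\gamma}$ is bounded above and below, $|V^I\Lambda_z|\le C_{|I|}/\ell$, and $\Lambda_z=0$ for $\tau\ge2$. Thus \eqref{gest} follows from \eqref{small}, the product and chain rules, $[A]_0\le C$, and Lemma~\ref{lem:nonlocal}.

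By Lemma~\ref{lem:local},
\[
R_c=\int\chi_\rho\,\mathcal I_1\,dY+\int(\chi_\ell-\chi_\rho)\,\mathcal I_2\,dY+\int(1-\chi_\ell)\,\mathcal I_2\,dY,
\]
where
\begin{align*}
\mathcal I_1&=\big\langle O(h(X)\xi-h(Y)\zeta)\big\rangle\varphi(Y)-2\pi\big\langle O(h(X)(\xi-\zeta))\big\rangle h_z(X),\\
\mathcal I_2&=\big\langle O(h(X)\xi-h(Y)\zeta)-O(0)\big\rangle\varphi(Y)+O(0)(\varphi-2\pi h_z)(Y).
\end{align*}
The first two integrals are differentiated by the rule \eqref{rule}. Let $|I|\le k+1$.

\emph{The region $d\le\rho/2$.} For $a\in[0,1]$ put
\[
y_a=h(X)(\xi-\zeta)-a\,(h(Y)-h(X))\zeta .
\]
By \eqref{lip} and \eqref{sizes},
\[
|\bV^I(h(Y)-h(X))|\le C_k\mu d,\qquad|\bV^I(\varphi(Y)-2\pi h_z(X))|\le C_kE\mu\,(d/\ell+\mu^2).
\]
In particular $|y_a|+d$ is comparable to $h|\xi-\zeta|+d$, and $|\bV^Iy_a|\le C_k(|y_a|+d)$. Writing $O(y_1)-O(y_0)=\int_0^1\partial_aO(y_a)\,da$ and using \eqref{oseen}, we get
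\[
|\bV^I\mathcal I_1|\le C_kE\mu\,(d/\ell+\mu)\,\big\langle(h|\xi-\zeta|+d)^{-3}\big\rangle .
\]
The integral of this over $d\le\rho/2$ is at most $C_kE\mu(\rho/\ell+\mu\Lambda)\le C_kE\mu^{1+\eps}$.

\emph{The region $\rho/4\le d\le\ell/2$.} Here $|\bV^I(h(X)\xi-h(Y)\zeta)|\le C_k\mu\ell\le C_kd$. Hence
\[
|\bV^I\mathcal I_2|\le C_kE(\mu^2\ell d^{-4}+\mu^3d^{-3})\le C_kE\mu^2\ell d^{-4}.
\]
The integral is at most $C_kE\mu^2\ell/\rho=C_kE\mu^{2-\eps}\le C_kE\mu^{1+\eps}$.

\emph{The region $d\ge\ell/4$.} Put $\mu_d=\delta\min\{d,1\}^{\gamma-1}$. By Lemma~\ref{lem:scales}, $h(X)$ and $h(Y)$ are $O(\mu_dd)$, $\varphi(Y)$ is $O(E\mu_d)$, and $(\varphi-2\pi h_z)(Y)$ is $O(E\mu_d^3)$. The same holds for their $V$-derivatives. As for $T_2$, we commute the factors $S$ and apply the factors $Z$ in $X$ only. If there is at least one factor $Z$, the resulting integrand is bounded by
\[
C_kE\,\mu_d^2\,\ell d^{-4}\le C_kE\,(\delta d^{\gamma-1})^{1+\eps}\ell d^{-4}.
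\]
Since $(\gamma-1)(1+\eps)\le\gamma/2$, its integral is at most $C_kE\mu^{1+\eps}$ by \eqref{far}. The third integral in $R_c$ is odd, so Lemma~\ref{lem:tame} covers the words without $Z$.
\end{proof}

\section{Proof of Theorem \ref{thm:vel} (Velocity Estimate)}\label{sec:velocity}

For a tensor field $\Sigma$ let
\[
\cD\Sigma(t)=-\int_0^\infty e^{s\Delta}\mathbb P\Div\Sigma(t-s)\,ds .
\]

\begin{lemma}[\textbf{Tangential Regularity}]\label{lem:tan}
We have $\|u_c\|_{\cL(E),k}\le C_k\delta^{7/8}$. The map $\cD$ is tame with bound $\delta^{-1/2}$ on $\cL(E)$. On tensor fields that are equivariant under our symmetries, $M\cD:\cL(E)\to\cW(E\mu^{1+\eps})$ is tame with bound $\delta^{-5/4}$. The fields $u_c$ and $\cD\Sigma$ are H\"older continuous in $x$, uniformly in $t$.
\end{lemma}

\begin{proof}
For nonempty $I$, the function $V^Ix'$ is a finite sum of terms $\ell\,a\,\psi(x'/\ell)$, with $a$ regular of size $1$ and $\psi\in C_c^\infty(\R^2)^2$. By Lemma~\ref{lem:scales}, $V^Ix$ is therefore Lipschitz for the distance $\mathsf d=|x-y|+\sqrt s$ between $(x,t)$ and $(y,t-s)$. Also $V^I\Div V$ is bounded. By \eqref{diffs}, \eqref{rule} and \eqref{oseen}, the $k$-fold commutators of the operator with kernel $\nabla^j\cO(x-y,s)$, $j\in\{0,1\}$, have kernels $K$ with
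\begin{equation}\label{K}
|K|+\mathsf d\,|\nabla_xK|\le C_k\mathsf d^{-3-j}.
\end{equation}

By tangency, $|V^IF|\le C_kE\mu\Lambda^{-1}h^{-2}\mathbf 1_{\Omega_t}$ for $|I|\le k$. Let $q=\frac{\gamma-1}{12\gamma}$. The mean of $\mathsf d^{-3}$ over the cross section of the thread at $Y$ is at most $Ch(Y)^{-q}d^{q-3}$, and $\mu\Lambda^{-1}h^{-q}\le C\delta^{1-q}$ everywhere. Thus
\[
|V^Iu_c|\le C_kE\delta^{1-q}\int e^{-c_0\delta s}d^{q-3}\,dY\le C_kE\delta^{1-3q/2}\le C_kE\delta^{7/8}.
\]
The same computation with $\mathsf d^{-3-q/2}$ in place of $\mathsf d^{-3}$ bounds the $C^{q/2}$-seminorm of $u_c$ in $x$.

Let $\cD'$ be a $k$-fold commutator of $\cD$, with $k\ge0$, and let $|\Sigma|\le E$. Integrating \eqref{K} in $y$ gives $|\cD'\Sigma|\le C_k\delta^{-1/2}E$. For $|e|\le1$ it also gives
\begin{equation}\label{loglip}
\begin{aligned}
|\cD'\Sigma(x+e,t)-\cD'\Sigma(x,t)|&\le C_kE\int_0^\infty\min\Big\{\frac1{\sqrt s},\frac{|e|}s\Big\}e^{-c_0\delta s}\,ds\\
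&\le C_kE\,|e|\log\frac2{\delta|e|}.
\end{aligned}
\end{equation}
This proves the assertions on $\cD$. For $v=\cD\Sigma$, formula \eqref{flux} reads
\[
ZMv=\frac1\pi\int_{\partial\D}\Big(\frac{Zh}h\big(v_3(h\xi,z,t)-Mv\big)-\frac\ell h\,\xi\cdot\big(v'(h\xi,z,t)-v'(0,z,t)\big)\Big)d\xi .
\]
Only differences of $v$ over distances at most $2h$ occur here, and the evaluations commute with $V$. By \eqref{loglip}, the $k$-fold commutators of $ZM\cD$, applied to $\Sigma$, are bounded by $C_kE\ell\Lambda$. Since $\Lambda\le C\mu^{-\eps_0}$ and $(\gamma-1)(1+2\eps_0)<1$, we have $\ell\Lambda\le C\delta^{-5/4}\mu^{1+\eps}$. For equivariant $\Sigma$ the function $M\cD\Sigma$ is odd, and the two parts of Lemma~\ref{lem:tame} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vel}]
We have $\mathcal XU=\psi_1U+\psi_2ZU$, where $\psi_1,\psi_2$ are bounded together with their $V$-derivatives. By Lemma~\ref{lem:P} and $\mu\le\delta$, the map $\Pi:\cW(E\mu^{1+\eps})\to\cL(E)$ is tame with bound $\delta$. Consider the equation
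\begin{equation}\label{ufix}
u=u_c-\Pi R_c+(\cD-\Pi M\cD)(u\otimes u)
\end{equation}
for symmetric fields. By Lemmas~\ref{lem:slender} and \ref{lem:tan} and by \eqref{leibniz}, its right side has $\|\cdot\|_{\cL(E),k}$-norm at most
\[
C_k\delta^{7/8}+C\delta^{-1/2}\|u\|_0\|u\|_k+C_k\delta^{-1/2}\|u\|_{k-1}^2 .
\]
For small $\delta$, it is a contraction on a ball of radius $C\delta^{7/8}$ in $\cL(E)$. On this ball the coefficient of $\|u\|_k$ is $C\delta^{3/8}\le\frac12$, for every $k$. By induction on $k$, the iterates starting from $0$ satisfy $\|u\|_k\le C_k\delta^{7/8}$, and so does the fixed point. Put
\[
R=R_c+M\cD(u\otimes u).
\]
Then \eqref{Rest} holds, because $\delta^{7/4}\delta^{-5/4}\le1$. Equation \eqref{ufix} is \eqref{mild}. Applying $M$ to it gives \eqref{mean}, with $g$ from \eqref{gdef}.

Finally, let $(G_n,B_n)\to(G,B)$ with each norm bounded. By compactness and the uniqueness in Theorem~\ref{thm:pme}, $A_n\to A$ in $C^\infty_{\mathrm{loc}}$; the initial value is preserved by \eqref{A2}. The functions $g_n,R_n$ are precompact in $C^\infty_{\mathrm{loc}}$. The fields $u_n$ are locally equicontinuous, since they are locally uniformly H\"older in $x$ and have bounded $S$-derivatives. By dominated convergence, every limit point satisfies the equations defining $g,R,u$. Uniqueness in the contraction principle identifies the limit.
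\end{proof}

\section{Proof of Theorem \ref{main} (Pinch-off)}\label{sec:proof}

\subsection{The Fixed Point}

Insert \eqref{mean} and $h^2=\delta^2A/\Lambda^2$ into \eqref{kin}. Since $\partial_t=-\delta\partial_\tau$ and $(AH_z)_z=\frac13(A^{3/2})_{zz}$, condition \eqref{kin} becomes $A_\tau=\frac13(A^{3/2})_{zz}+G^*+B^*$, where
\[
G^*=(Ag)_z+\frac{2A}\Lambda\big(\Lambda_\tau-\Lambda_z(H_z+g)\big),\qquad B^*=\frac{\Lambda^2}{\delta^3\ell}\,ZP(h^2R).
\]
These functions are smooth and even. So \eqref{kin} holds if $(G,B)$ is a fixed point of the map $(G,B)\mapsto(G^*,B^*)$.

The functions $\lambda\Lambda_\tau$ and $\ell\Lambda_z$ are bounded together with their $V$-derivatives and vanish for $\tau\ge2$. Hence \eqref{small}, \eqref{leibniz} and \eqref{gest} give
\[
\|G^*\|_{\cC^0(E\ell^{3\gamma-2}),k}\le\eps\big(C[A]_k+C_k([A]_{k-1})\big).
\]
For $k\ge6$ we use \eqref{Rest} at order $k-6$ and \eqref{P1} with $n=10$. For $|I|\le k+3$ this gives
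\[
|V^IB^*|\le C_k(\|(G,B)\|_{k-1})\,E\ell^{3\gamma-2}\mu^\eps\theta^{-10}.
\]
By the choice of $\nu$ we have $\mu^\eps\le\delta^\eps\lambda^{10\nu}$ and $10\nu\le\eps/2\le\frac18$. Therefore
\[
\mu^\eps\theta^{-10}\le\delta^{\eps/2}(\lambda/\hat\tau)^{10\nu}\le\eps\,(\lambda/\hat\tau)^{1/8}.
\]
Together with \eqref{A1} we obtain
\begin{equation}\label{self}
\|(G^*,B^*)\|_k\le\eps\big(C\|(G,B)\|_k+C_k(\|(G,B)\|_{k-1})\big)\qquad\text{for all }k\ge6 .
\end{equation}

With the constants of \eqref{self}, fix $\eps\le\eps_0$ such that $\eps C\le\frac12$ and $\eps C_6(\eta_0)\le\eta_0/2$. Then fix $\delta_0$ so that all previous smallness conditions hold for $\delta\le\delta_0$. Put $m_6=\eta_0$ and $m_k=2C_k(m_{k-1})$ for $k\ge7$. The set of admissible pairs with $\|(G,B)\|_k\le m_k$ for all $k\ge6$ is nonempty, convex and compact in $C^\infty_{\mathrm{loc}}(\R\times(0,\infty))^2$. By \eqref{self} and Theorem~\ref{thm:vel}, it is mapped continuously into itself. The Schauder-Tychonoff theorem gives a fixed point. The bounds $m_k$ do not depend on $\delta$.

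Let $h,u,R$ belong to this fixed point. Assertions 1 and 2 of Theorem~\ref{main} follow from Theorem~\ref{thm:pme}, because $\ell$ is comparable to $L$ and $\Lambda$ to $|\log(\delta L)|$.

\subsection{Smoothness of the Force}

Put $w=-\Pi R$ and $f=\partial_tw-\Delta w$. By \eqref{mild},
\begin{equation}\label{whole}
\partial_tu+\Div(u\otimes u)-\Delta u+\nabla\tilde p=F+f\qquad\text{in }\R^3\times(-\infty,0)
\end{equation}
for some $\tilde p$. By \eqref{P2} and \eqref{Rest}, for all $I$ and $n$,
\[
\big|V^I\big(R-h^{-2}P(h^2R)\big)\big|\le C_{I,n}\,E\,(\delta\hat\tau)^{n\nu}.
\]
Since $\ell\ge\hat\tau^\beta$, each ordinary derivative of this function or of $\chi(r/\ell)$ costs at most a factor $\hat\tau^{-\beta}$. Now $\nu>0$ is fixed and $n$ is arbitrary. So all derivatives of $w$ are $O(E(\delta\hat\tau)^N)$ for every $N$. Extended by zero to $t\ge0$, the force $f$ is smooth, solenoidal and satisfies assertion 4. Assertion 3 follows from this bound on $w$ and Theorem~\ref{thm:vel}.

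\subsection{Regularity before the Singular Time}

It remains to show that the solution is classical. Fix $t_1<0$; constants may now depend on $t_1$ and $\delta$. For $t\le t_1$, the fields $F$ and $w$ are $O(E)$ and supported in $r\le1$. So $u_c+w$ is $O(E)$ in $L^2$ of a period cell. By Young's inequality, $v\mapsto\cD(v\otimes u)$ is a contraction for both norms $\sup_{t\le t_1}E^{-1}\|v\|_{L^\infty}$ and $\sup_{t\le t_1}E^{-1}\|v\|_{L^2}$. Hence $u$ has finite kinetic energy per period.

Maximal $L^q$-regularity for \eqref{whole}, locally in time and for $2\le q<\infty$, gives first $\nabla u\in L^q$ and then $\partial_tu,\nabla^2u,\nabla\tilde p\in L^q$. Thus $u$, $\nabla u$ and $\tilde p$ do not jump across $\Gamma_t$. With
\[
p=\tilde p+2\cK\mathbf 1_{\Omega_t}
\]
we obtain \eqref{NSa} and \eqref{NSb}. Condition \eqref{NSc} is \eqref{kin}.

Away from the interface, all spatial derivatives of the bounded solution $u$ are locally bounded by Serrin's theorem \cite{Se}. All $S^ju$ are bounded too. The operators $S^{2j}+\Delta^j$ are elliptic in $(x,t)$, so $u$ is smooth there.

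Near the interface we use the coordinates $(\varrho,z,t)$ with $\varrho=r/h$, and the stream function $\psi=\int_0^ru_3\,r'\,dr'$. Then $u_3=r^{-1}\partial_r\psi$ and $u_r=-r^{-1}\partial_z\psi$ in the original variables. In the new coordinates, \eqref{Rest} shows that $\psi$ and $\partial_\varrho\psi$ are locally bounded with all their $(z,t)$-derivatives. On either side of $\varrho=1$, the curl of \eqref{NSa} is an equation
\[
\partial_\varrho^4\psi=\sum_{j\le3}\partial_\varrho^jL_j\psi+\sum_{j\le2}\partial_\varrho^jL_j'(u\otimes u)+\text{a smooth function},
\]
where $L_j,L_j'$ are differential operators in $(z,t)$ with smooth coefficients. Suppose that all $(z,t)$-derivatives of $\psi$ are of class $W^{n,\infty}$ in $\varrho$ on one side, with $n\ge1$. Then those of $u\otimes u$ are of class $W^{n-1,\infty}$, and the equation improves $n$ to $n+1$. By induction, $u$ is smooth up to the interface from each side. By \eqref{NSa} so is $\nabla p$. After normalizing $p$ by a function of time, \eqref{NSb} shows the same for $p$. This proves Theorem~\ref{main}, given Theorem~\ref{thm:pme}.\qed

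\section{Existence for the Approximate Thread Equation}\label{sec:pme}

In this section we prove Theorem~\ref{thm:pme}.

\subsection{Barriers and Existence}

Put $\mathcal A(H)=\frac12HH_{zz}+H_z^2$, so that
\[
(H^2)_\tau-\tfrac13(H^3)_{zz}=2H\big(H_\tau-\mathcal A(H)\big).
\]
Let $l=(\sin^2z+\tau^{2\beta})^{1/2}$, which is comparable to $\ell$ on bounded time intervals. For all $\tau>0$,
\[
|l_z|\le1,\qquad l\,l_{zz}=\cos2z-l_z^2,\qquad0\le l_\tau\le\beta l^{\gamma-1},\qquad\tau\le l^{2-\gamma}.
\]
Hence $\Psi=l^\gamma+\tau l^{2\gamma-2}$ satisfies $\Psi_\tau\ge l^{2\gamma-2}$ and $|\mathcal A(\Psi)|\le Cl^{2\gamma-2}$. Also $(l^\gamma)_{zz}\ge\gamma l^{\gamma-2}(\gamma-1-2\sin^2z)$, and so
\[
\mathcal A(l^\gamma)\ge\tfrac12\gamma(\gamma-1)\,l^{2\gamma-2}-2l^\gamma .
\]
For a large $\kappa_+$ and a small $\kappa_->0$, depending on $\gamma$, define
\[
H_+(z,\tau)=\Psi(z,\kappa_+\tau),\qquad H_-(z,\tau)=e^{-2\tau}l(z,\kappa_-\tau)^\gamma .
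\]
Then $H_-\le H_+$, and both equal $|\sin z|^\gamma$ at $\tau=0$. For $\tau\le2$ and $i\le2$,
\[
H_\pm\ge C^{-1}\ell^\gamma,\qquad|\partial_z^iH_\pm|\le C\ell^{\gamma-i},\qquad\pm\big(\partial_\tau H_\pm-\mathcal A(H_\pm)\big)\ge C^{-1}\ell^{2\gamma-2}.
\]

Let $b=\int_0^\tau B\,d\tau'$. For $\tau\le2$, the function $\lambda$ is comparable to $|\sin z|^{2-\gamma}+\tau$. Since $2\gamma>2$, we get for $i\le2$
\[
|\partial_z^ib|\le C\eta_0\int_0^\tau\ell^{2\gamma-i}\lambda^{-7/8}\hat\tau^{-1/8}\,d\tau'\le C\eta_0\ell^{2\gamma-i}.
\]
Therefore $A_\pm=H_\pm^2+b$ satisfies
\[
\partial_\tau A_\pm-\tfrac13(A_\pm^{3/2})_{zz}-G-B=2H_\pm\big(\partial_\tau H_\pm-\mathcal A(H_\pm)\big)+O(\eta_0\ell^{3\gamma-2}).
\]
For small $\eta_0$, the functions $A_-$ and $A_+$ are thus a subsolution and a supersolution for $\tau\le2$, and both are comparable to $\ell^{2\gamma}$. So far we used only $E\le1$. In particular $A_-(\cdot,2)\ge2a_0$, where $a_0\in(0,1)$ depends only on $\gamma$. We fix
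\[
c_0=\tfrac14\sqrt{a_0},\qquad\text{and then require}\quad\eta_0\le a_0c_0 .
\]

For small $\tau_1>0$, solve the equation in \eqref{pme} with initial value $A_-(\cdot,\tau_1)$ at time $\tau_1$. By comparison, the solution lies between $A_-$ and $A_+$ up to time $2$. For $\tau\ge2$ we have $|G+B|\le\eta_0E$, and comparison with functions of $\tau$ alone gives $a_0\le A\le C$. The equation stays uniformly parabolic, so the solution is global and smooth \cite[Chapter V]{LSU}. Letting $\tau_1\to0$ and using interior estimates, we obtain a smooth solution with the same bounds. The barriers show that it attains the initial value continuously.

For two positive solutions, $\int_0^\pi|A_1-A_2|\,dz$ is nonincreasing in $\tau$. This gives uniqueness, and hence evenness.

\subsection{Uniform Regularity}

We use three standard local estimates for
\[
v_\tau-a_2v_{zz}-a_1v_z=Q,\qquad C^{-1}\le a_2\le C,
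\]
on a rectangle of fixed size. They bound $v$ on a smaller rectangle, away from the sides and the bottom, by a constant times $\sup|v|$ plus the stated norm of $Q$.
\begin{enumerate}
\item[(L1)] If $a_1=0$ and $Q\in L^6$, then $v$ is H\"older continuous. This is the Krylov-Safonov estimate \cite[Chapter VII]{Li}.
\item[(L2)] If in addition $a_2$ is H\"older continuous, then $v\in W^{2,1}_6\subset L^\infty_\tau C^{1,1/2}_z$ \cite[Chapter IV]{LSU}.
\item[(L3)] If $a_1,a_2,Q\in L^\infty_\tau C^{1/2}_z$, then $v\in L^\infty_\tau C^{2,1/2}_z$ \cite{Br,KP}. No regularity in time is needed.
\end{enumerate}
If $v$ continuously attains a value in $C^3$ at the bottom, the estimates hold up to the bottom, with the $C^3$-norm of that value added, and the rectangle may be arbitrarily short. To see this, subtract the initial value and extend by zero to earlier times. In (L3) we may also add to $Q$ a term in $L^1_\tau C^3_z$, by subtracting its primitive in $\tau$ from $v$.

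Fix $(z_0,\tau_0)$ with $\tau_0>0$, and let $\ell_0,\lambda_0$ be the values of $\ell,\lambda$ there. On the rectangle
\[
|z-z_0|\le\ell_0/4,\qquad\max\{0,\tau_0-\lambda_0/4\}\le\tau\le\tau_0,
\]
the function $\ell$ is comparable to $\ell_0$. We measure $z$, $\tau$ and $A$ in units of $\ell_0$, $\lambda_0$ and $\ell_0^{2\gamma}$. Equation \eqref{pme} keeps its form, since $\lambda_0\ell_0^\gamma=\ell_0^2$. Now $A$ is bounded above and below, $G$ is bounded in $L^\infty_\tau C^{1/2}_z$, and $B$ is bounded in $L^6_\tau C^3_z$. If the rectangle reaches $\tau=0$, the initial value is bounded in every $C^j$. All these bounds are independent of $(z_0,\tau_0)$.

\emph{The case $k=0$.} The function $v=A^{3/2}$ solves $v_\tau-\frac12\sqrt A\,v_{zz}=\frac32\sqrt A\,(G+B)$. By (L1) and (L2), $A$ is H\"older continuous and bounded in $L^\infty_\tau C^{1,1/2}_z$. Then (L3) applies to
\begin{equation}\label{nondiv}
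A_\tau-\tfrac12\sqrt A\,A_{zz}-\frac{A_z}{4\sqrt A}\,A_z=G+B .
\end{equation}
This gives the bound in \eqref{A1} for $k=0$ and $\tau\le3$.

For $\tau\ge2$ let $\bar A(\tau)$ be the mean of $A$, and let $\Xi=\int_0^z(A-\bar A)\,dz'$. Then $\Xi$ vanishes at $z=0$ and $z=\frac\pi2$, and
\[
\Xi_\tau-\tfrac12\sqrt A\,\Xi_{zz}=O(E).
\]
Since $\frac12\sqrt A\ge2c_0$, comparison with $\pm CE\cos(z-\frac\pi4)$ on $[0,\frac\pi2]$ gives $|\Xi|\le CE$. By (L2), $|A-\bar A|=|\Xi_z|\le CE$. Also $|\bar A_\tau|\le\eta_0E$. So $\bar A$ has a limit $A_\infty$, and $|A-A_\infty|\le CE$. Applying (L3) to $A-A_\infty$ completes \eqref{A1} for $k=0$. Estimate \eqref{A2} follows from \eqref{nondiv}.

\emph{The case $k\ge1$.} Assume \eqref{A1} and \eqref{A2} for $k-1$, and let $v=V^IA$ with $|I|=k$. Then $v$ is $ZV^{I'}A$ or $\hat\tau\partial_\tau V^{I'}A$ with $|I'|=k-1$. By the induction hypothesis and the equation for $V^{I'}A$, the rescaled $L^\infty_\tau C^{1/2}_z$-norm of $v$ is at most $C_k(\|(G,B)\|_{k-1})$. For the same reason $v$ is continuous up to $\tau=0$ away from $z\in\pi\mathbb Z$. Its initial value is $Z^k|\sin z|^{2\gamma}$ if $V^I=Z^k$, and zero otherwise.

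We differentiate \eqref{nondiv}, using $[\partial_\tau,Z]=\ell^{-1}\ell_\tau Z$ and $[\partial_\tau,S]=(\partial_\tau\hat\tau)\partial_\tau$, and eliminate the lower order time derivatives by the equation. The result is
\begin{equation}\label{diffeq}
v_\tau-\tfrac12\sqrt A\,v_{zz}-\frac{A_z}{2\sqrt A}\,v_z=V^IG+V^IB+Q_1+Q_2 .
\end{equation}
Here $Q_2$ is a linear combination of the $V^{I'}B$ with $|I'|<k$. The term $Q_1$ involves only $v$ itself, $V^{I'}G$, and $Z^iV^{I'}A$ with $i\le2$ and $|I'|<k$. After rescaling, the norms of $Q_1$ in $L^\infty_\tau C^{1/2}_z$ and of $Q_2$ in $L^1_\tau C^3_z$ are at most $C_k(\|(G,B)\|_{k-1})$. For $\tau\ge2$ these bounds, and the bound on $v$, carry an extra factor $E$. Indeed, each term then contains $G$, $B$, or a derivative of $A$, $G$ or $B$.

The operator on the left of \eqref{diffeq} does not depend on $k$, so neither does the constant in (L3). This proves \eqref{A1}. Finally, \eqref{A2} is read off from \eqref{diffeq}. The proof of Theorem~\ref{thm:pme} is complete.\qed

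\begin{thebibliography}{99}

\bibitem{Ab} H.~Abels. On generalized solutions of two-phase flows for viscous incompressible fluids. \emph{Interfaces Free Bound.}, 9:31--65, 2007.

\bibitem{AFM} H.~Abels, J.~Fischer, and M.~Moser. Approximation of classical two-phase flows of viscous incompressible fluids by a Navier-Stokes/Allen-Cahn system. arXiv:2311.02997, 2023.

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu. Extending the C\'ordoba-Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing. arXiv:2609.16470, 2026.

\bibitem{Br} A.~Brandt. Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle. \emph{Israel J. Math.}, 7:254--262, 1969.

\bibitem{CCFGG} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano. Splash singularities for the free boundary Navier-Stokes equations. arXiv:1504.02775, 2015.

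\bibitem{Ch} J.-Y. Chemin. Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 26:517--542, 1993.

\bibitem{CBEN} I.~Cohen, M.~P. Brenner, J.~Eggers, and S.~R. Nagel. Two fluid drop snap-off problem: experiments and theory. \emph{Phys. Rev. Lett.}, 83:1147--1150, 1999.

\bibitem{CM} D.~C\'ordoba and L.~Mart\'inez-Zoroa. Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source. arXiv:2410.22920, 2024.

\bibitem{CS1} D.~Coutand and S.~Shkoller. On the impossibility of finite-time splash singularities for vortex sheets. \emph{Arch. Ration. Mech. Anal.}, 221:987--1033, 2016.

\bibitem{CS2} D.~Coutand and S.~Shkoller. On the splash singularity for the free-surface of a Navier-Stokes fluid. \emph{Ann. Inst. H. Poincar\'e C}, 36:475--503, 2019.

\bibitem{Eg} J.~Eggers. Universal pinching of 3D axisymmetric free-surface flow. \emph{Phys. Rev. Lett.}, 71:3458--3460, 1993.

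\bibitem{FIL} C.~Fefferman, A.~D. Ionescu, and V.~Lie. On the absence of splash singularities in the case of two-fluid interfaces. \emph{Duke Math. J.}, 165:417--462, 2016.

\bibitem{FH} J.~Fischer and S.~Hensel. Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension. \emph{Arch. Ration. Mech. Anal.}, 236:967--1087, 2020.

\bibitem{GG} Y.~Giga and Z.~Gu. On existence of a collapsed bubble with surface tension in viscous incompressible fluid. arXiv:2606.31266, 2026.

\bibitem{KR} J.~B. Keller and S.~I. Rubinow. Slender-body theory for slow viscous flow. \emph{J. Fluid Mech.}, 75:705--714, 1976.

\bibitem{KP} N.~V. Krylov and E.~Priola. Elliptic and parabolic second-order PDEs with growing coefficients. \emph{Comm. Partial Differential Equations}, 35:1--22, 2010.

\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva. \emph{Linear and quasi-linear equations of parabolic type}. Amer. Math. Soc., 1968.

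\bibitem{LR} Z.~Lei and X.~Ren. A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing. arXiv:2611.41379, 2026.

\bibitem{Le} P.~G. Lemari\'e-Rieusset. \emph{Recent developments in the Navier-Stokes problem}. Chapman \& Hall/CRC, 2002.

\bibitem{Li} G.~M. Lieberman. \emph{Second order parabolic differential equations}. World Scientific, 1996.

\bibitem{LS} J.~R. Lister and H.~A. Stone. Capillary breakup of a viscous thread surrounded by another viscous fluid. \emph{Phys. Fluids}, 10:2758--2764, 1998.

\bibitem{MOS} Y.~Mori, L.~Ohm, and D.~Spirn. Theoretical justification and error analysis for slender body theory. \emph{Comm. Pure Appl. Math.}, 73:1245--1314, 2020.

\bibitem{Na} J.~Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.}, 63:20--63, 1956.

\bibitem{OA} OpenAI. Finite time blowup for Navier-Stokes. Manuscript, 2026.

\bibitem{Pa} D.~T. Papageorgiou. On the breakup of viscous liquid threads. \emph{Phys. Fluids}, 7:1529--1544, 1995.

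\bibitem{PS} J.~Pr\"uss and G.~Simonett. \emph{Moving interfaces and quasilinear parabolic evolution equations}. Birkh\"auser, 2016.

\bibitem{Re} M.~Renardy. Finite time breakup of viscous filaments. \emph{Z. Angew. Math. Phys.}, 52:881--887, 2001.

\bibitem{Se} J.~Serrin. On the interior regularity of weak solutions of the Navier-Stokes equations. \emph{Arch. Rational Mech. Anal.}, 9:187--195, 1962.

\bibitem{To} S.~Tomotika. On the instability of a cylindrical thread of a viscous liquid surrounded by another viscous fluid. \emph{Proc. Roy. Soc. London A}, 150:322--337, 1935.

\bibitem{Va} J.~L. V\'azquez. \emph{The porous medium equation}. Oxford University Press, 2007.

\end{thebibliography}

\end{document}
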